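\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Rn}{{\mathbb R}^n}
\newcommand{\Wn}{W^{1,2}(\Rn)}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\D}{\Delta}
\newcommand{\h}{\mathfrak h}
\newcommand{\ts}{\mathsf t}
\newcommand{\conv}{\operatorname{conv}}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\rule{2mm}{2mm}\medskip}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{remark}[Theorem]{Remark}
\newenvironment{Remark}{\begin{remark}\rm}{\end{remark}}

\title{The limit densities of positive solutions of\\
nonlinear Schr\"odinger equations with potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Our subject is the distribution in space of the positive solutions of the semiclassical Schr\"odinger equation
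\begin{equation}\tag{NLS}
-\hbar^2\D v+v+V(y)v=v^p,\qquad v\in\Wn,\ v>0,
\end{equation}
as $\hbar\to0$, and of its high frequency counterpart
\begin{equation}\tag{HF}
-\D v+\lambda v+V(y)v=v^p,\qquad v\in\Wn,\ v>0,
\end{equation}
as $\lambda\to\infty$. Here $n\ge2$, $p>1$, and $p<\frac{n+2}{n-2}$ if $n\geq3$. Our standing hypotheses are
\begin{description}
\item[$(V1)$] $V\in C^\infty(\Rn)$, and $V$, $\n V$ are bounded;
\item[$(V2)$] in the case of (NLS), $1+V$ has a positive lower bound.
\end{description}
We say that a family, or a sequence, of functions $v$ has the \emph{limit density} $\mu$ if $v\to0$ uniformly outside some ball and the probability measures $v^2dy/\int v^2$ converge weakly to $\mu$. The problem is to find all the limit densities.

Solutions of bounded energy are made of spikes, which approach critical points of $V$, see \cite{W}. Conversely, spikes exist at nondegenerate and at topologically stable critical points \cite{FW,Oh,ABC,dPF}. Ambrosetti, Malchiodi and Secchi \cite{AMS} bounded the number of such solutions from below by the cup length of a critical manifold. Clusters with a fixed number of spikes were found at maxima and saddles in \cite{KW,BT,DR}.

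When the energy is unbounded, the critical set no longer determines the location of the solutions. Dimension one is well understood, see \cite{FMT}. In higher dimension several special families are known. There are layers on spheres and on other weighted minimal submanifolds \cite{AMN,dPKW,MSY}. There are rings of spikes far from the origin \cite{WY,dPWY}; see \cite{Z} for recent progress on the related multiplicity problem. Hexagonal clusters are studied by formal asymptotics in \cite{KoW}. As far as we know, no condition which is both necessary and sufficient has been found.

Recall that a field $X$ is \emph{monotone} if $(X(y)-X(z))\cdot(y-z)\ge0$ for all $y,z$ in its domain. We call a compactly supported probability measure $\mu$ \emph{balanced} for $V$ if
\begin{equation}\tag{B}
\int X\cdot\n V\,d\mu\le0\qquad\text{for every monotone }X\in C^1(\Rn,\Rn).
\end{equation}
Mechanically, (B) says that the mass $\mu$ can be held at rest in the force field $-\n V$ by weightless cables, which pull but cannot push; compare \cite{BMMS}. We prove the following.

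\begin{description}
\item[$(i)$] Let $n=2$ or $3$. Suppose that $V$ stays strictly above its limit at infinity and that its critical set has empty interior. Then the limit densities of solutions of (HF) are \emph{exactly} the balanced measures, see Theorem \ref{th:HF}. Nothing is assumed about the energy, the Morse index or the shape of the solutions.

\item[$(ii)$] In every dimension, the same criterion describes all the solutions of (NLS) which concentrate at a scale $\hbar^\sigma$, $\frac{n-1}{n+1}<\sigma<1$, around a nondegenerate maximum whose Hessian has simple eigenvalues. It also holds for radial $V$. In that case the limit densities are \emph{all} the compactly supported probability measures with barycentre $0$. See Theorem \ref{th:NLS}.

\item[$(iii)$] The existence part holds for all $n\ge2$, all $\sigma\in(0,1)$, and all large $\lambda$ or small $\hbar$, with no gap condition. The solutions are networks of spikes, see Proposition \ref{pr:real}.
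\end{description}

For $n\ge4$ in $(i)$, and for the remaining $\sigma$ in $(ii)$, we prove the necessity of (B) only under a polynomial bound on the mass. We do not treat (NLS) at the scale $\sigma=0$.

Necessity is proved in Section \ref{sec:nec}. A flux inequality shows that the solutions split into spikes. It is an infinitesimal form of the continuous Steiner symmetrization used in \cite{Br,CHVY}. Condition (B) then expresses the fact that positive spikes attract each other.

For the converse, in Section \ref{sec:nets} we approximate $\mu$ by finite nets of cables with all angles larger than $\pi/3$. In Section \ref{sec:real} we replace each cable by a chain of spikes. Chains and their junctions come from \cite{Ma,AMW}. Flexible networks, and the insertion of small networks at the vertices, come from the work of Ao, Musso, Pacard and Wei \cite{AMPW} on sign-changing solutions without potential. Our networks must reach an arbitrary balanced measure by attraction alone. To concentrate mass at prescribed points we hang long fringes of spikes from the chains.

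\medskip\noindent{\bf Notation}
\begin{itemize}
\item $c,C,\gamma$ are positive constants which may change from line to line. They never depend on the small parameter or on the number of spikes.
\item A \emph{Killing field} is a map $X(y)=\Omega y+X(0)$ with $\Omega$ skew-symmetric.
\item $C_0$ is the space of continuous functions on $\Rn$ which vanish at infinity.
\end{itemize}

\section{Preliminaries}\label{sec:prel}

After rescaling, see Section \ref{sec:main}, both equations take the form
\begin{equation}\tag{$P_\e$}
-\D u+V_\e(x)u=u^p,\qquad u\in\Wn,\ u>0,
\end{equation}
with $\e\to0$, where
\begin{description}
\item[$(A1)$] $V_\e\in C^1$, $c\le V_\e\le C$ and $|\n V_\e|\le C$;
\item[$(A2)$] $V_\e(x)=1+\e^\kappa W_\e(\e x)$ with $\kappa>0$, and there are $W\in C^3(\Rn)$, $s>0$ such that $W_\e-W=O(\e^s)$ in $C^1$ on every bounded set.
\end{description}
These hypotheses are in force in Sections \ref{sec:prel}--\ref{sec:real}. The limit density of solutions $u_\e$ means that of $u_\e(\cdot/\e)$, and ``balanced'' refers to $W$. We denote by $\h$ the space of Killing fields $X$ such that $X\cdot\n W_\e\equiv0$ for all $\e$. Usually $\h=\{0\}$.

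Let $U$ be the positive radial decaying solution of $-\D U+U=U^p$. It is unique, $U(r)\sim cr^{-(n-1)/2}e^{-r}$ and $U'/U\to-1$. The bounded solutions of the linearized equation are spanned by the $\partial_iU$. See \cite{Kw,Oh}.

The attraction between two spikes is
$$
F(x)=\int U^p(z)\n U(z-x)\,dz=-\n I(x)=\psi(|x|)\frac{x}{|x|},\qquad I=U^p*U .
$$
Dominated convergence gives $I\sim cU$ and $I'/I\to-1$. Moreover $\D I=I-U^p*U^p$, and the last term and its gradient are $o(U)$. Hence $\psi\sim cU$, $\psi'/\psi\to-1$ and $\psi''/\psi\to1$. So $F$, restricted to a neighbourhood of infinity, has an inverse $\xi$, defined for small $P\ne0$, and as $t\to0$
\begin{equation}\label{eq:xi}
\xi(P)=L(|P|)\frac P{|P|},\qquad L(t)\sim\log\frac1t,\quad tL'(t)\to-1,\quad t^2L''(t)=O(1).
\end{equation}

A \emph{configuration} is a finite set of points $x_1,\dots,x_k$ in a ball $B_{R/\e}$, with $R$ fixed. Its minimal distance, always large, is denoted by $D$. We put $r_{ij}=|x_i-x_j|$, $U_i=U(\cdot-x_i)$ and $Z_i=(\chi\n U)(\cdot-x_i)$, where $\chi\ge0$ is a nonzero smooth radial function supported in $B_1$. The Voronoi cell of $x_i$ is called $\mathcal C_i$.

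\section{The finite dimensional reduction}

We consider the projected equation
\begin{equation}\label{eq:proj}
-\D u+V_\e u=u_+^p+\sum_ic_i\cdot Z_i,\qquad u\in C_0,\quad c_i\in\Rn .
\end{equation}

\subsection{Solving the projected equation}

Reductions which are uniform in $k$ are well known, see \cite{LNW,AMPW}. We need only a crude one.

\begin{Lemma}\label{lem:LS}
For $\e$ small and $D$ large, \eqref{eq:proj} has a solution, continuous with respect to the configuration, such that
$$
\Big\|u-\sum U_i\Big\|_\infty+\max|c_i|\le C(\e^\kappa+e^{-D/3}).
$$
\end{Lemma}
\begin{pf}
Let $\bar u=\sum U_i$ and consider, in $C_0$, the linear problem
$$
(-\D+V_\e-p\bar u^{p-1})\phi=h+\sum c_i\cdot Z_i,\qquad\int\phi Z_i=0 .
$$
Testing with $Z_i$ gives $|c_i|\le C(\|\phi\|_\infty+\|h\|_\infty)$. We claim that $\|\phi\|_\infty\le C\|h\|_\infty$. If not, there is a sequence with $\e\to0$, $D\to\infty$, $\|\phi\|_\infty=1$ and $\|h\|_\infty\to0$. By the maximum principle $|\phi|$ attains its maximum within bounded distance of some $x_i$. Centring there, we find in the limit a bounded $\phi\ne0$ and $c_0\in\Rn$ with
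$$
(-\D+1-pU^{p-1})\phi=c_0\cdot\chi\n U,\qquad\int\phi\chi\n U=0 .
$$
Testing with $\n U$ gives $c_0=0$, and this contradicts the nondegeneracy of $U$.

By the Fredholm alternative the linear problem is uniquely solvable. The error of $\bar u$ in the equation is $O(\e^\kappa+e^{-D/3})$ in $C_0$. On the ball of radius $t$ of $C_0$, the nonlinear remainder has Lipschitz constant $O(t^{\min\{1,p-1\}})$. The contraction principle with parameters completes the proof.
\end{pf}

\subsection{The forces between spikes}

We shall add the reduced equations along very long chains. For this it is essential that the errors, too, obey the law of action and reaction. Set
$$
w=\tfrac12\,\e^{1+\kappa}\int U^2 .
$$

\begin{Lemma}\label{lem:force}
Let $u$ solve \eqref{eq:proj}, and let $\tau=\|u-\sum U_i\|_\infty+\max|c_i|+e^{-D}+\e$ be small. Then $u$ decays exponentially, and there are vectors $F_{ij}=-F_{ji}$ and $g_i$ such that
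\begin{gather}
\mathcal R_i:=\int(c_i\cdot Z_i)\n u=\sum_{j\ne i}F_{ij}-g_i,\label{eq:bal}\\
|F_{ij}-F(x_j-x_i)|\le C\tau^\gamma\psi(r_{ij})+\e^{\kappa+2}e^{-\gamma r_{ij}},\qquad
|g_i-w\n W(\e x_i)|\le C\tau^\gamma w.\label{eq:est}
\end{gather}
Moreover $|c_i|\le C|\mathcal R_i|$. For the solutions of Lemma \ref{lem:LS}, $F_{ij}$ and $g_i$ depend continuously on the configuration.
\end{Lemma}
\begin{pf}
Let $\Lambda=4(\kappa+3)$. Fix $\eta\in(\frac12,1)$ with $(p+1)\eta>2$ and $(1-\eta)\Lambda<\kappa/2$, and fix $\eta_0\in(0,\frac12)$ with $\eta_0^2<\inf_{\e,x}V_\e$. Write $r=|x-x_i|$ and
$$
\omega_i=e^{-\eta r}+e^{-1/\sqrt\e-\eta_0r}.
$$
Any quantity bounded by $Ce^{-1/\sqrt\e-\gamma r}$ will be denoted by $\varrho(r)$.

For $r\le1/\e$ we have $V_\e=1+O(\e^\kappa)$. For $r\ge1/\e$ the first term of $\omega_i$ is negligible compared with the second. Hence $(-\D+V_\e)\omega_i\ge c\,\omega_i$ in $\Rn$. Since $u$ is small away from the $x_i$, the maximum principle gives $|u|\le C\sum\omega_j$. Therefore
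\begin{equation}\label{eq:dec}
|u|\le C(1+r)^n\omega_i,\qquad|u-U_i|\le C\tau^{1/3}\qquad\text{in }\mathcal C_i .
\end{equation}
Let $f_i$ be the right hand side of \eqref{eq:proj} multiplied by the characteristic function of $\mathcal C_i$. Put $u_i=(-\D+V_\e)^{-1}f_i$. Then $u=\sum u_i$ and $|u_i|\le C\omega_i$. Since $p\eta>1$, interpolation between the bounds \eqref{eq:dec} gives
$$
|f_i-U_i^p|\le C\tau^\gamma e^{-(1+\gamma)r}+\varrho(r).
$$
Now $(-\D+1)(u_i-U_i)=f_i-U_i^p-(V_\e-1)u_i$. Convolving with the Bessel kernel and with its gradient, we obtain
\begin{equation}\label{eq:ui}
|u_i-U_i|+|\n(u_i-U_i)|\le C\tau^\gamma U_i+C\e^\kappa e^{-\eta r}+\varrho(r).
\end{equation}
Integration by parts yields the exact identities
$$
\int f_i\n u_j+\int f_j\n u_i=-\int u_iu_j\n V_\e,\qquad
\int f_i\n u=\mathcal R_i+\sum_{j\ne i}B_{ij},
$$
where $B_{ij}=-B_{ji}$ is the integral of $\frac{u_+^{p+1}}{p+1}\frac{x_j-x_i}{r_{ij}}$ over the common face of $\mathcal C_i$ and $\mathcal C_j$. So \eqref{eq:bal} holds with
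$$
F_{ij}=\frac12\int(f_i\n u_j-f_j\n u_i)-B_{ij},\qquad g_i=\frac12\int u_iu\,\n V_\e .
$$
The estimate of $g_i$ follows from \eqref{eq:ui} and $(A2)$. On the common face $r\ge r_{ij}/2$, so $|B_{ij}|\le Ce^{-(1+\gamma)r_{ij}}+\varrho(r_{ij})$. Since $e^{-(1+\gamma)|\cdot|}*U\le CU$, we get
$$
|F_{ij}-F(x_j-x_i)|\le C\tau^\gamma\psi(r_{ij})+C\e^\kappa r_{ij}^ne^{-\eta r_{ij}}+\varrho(r_{ij}).
$$
The middle term is at most $C\e^{\kappa/3}\psi(r_{ij})$ if $r_{ij}\le\Lambda\log\frac1\e$, and at most $C\e^{\kappa+3}e^{-\gamma r_{ij}}$ otherwise. This proves \eqref{eq:est}.

The matrix $\int\n u\otimes Z_i$ is close to a positive multiple of the identity, so $|c_i|\le C|\mathcal R_i|$. Continuity follows from the formulas for $F_{ij}$ and $g_i$ by dominated convergence.
\end{pf}

\begin{Remark}\label{rem:emp}
By \eqref{eq:dec}, when $\tau\to0$ the normalized measures $u(y/\e)^2dy$ have the same weak limits as $\frac1k\sum\delta_{\e x_i}$.
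\end{Remark}

\section{Limit densities are balanced}\label{sec:nec}

A \emph{chord} of a function $u$ in the unit direction $e$ is a bounded component of the intersection of a set $\{u>h\}$ with a line parallel to $e$, such that $\partial_eu\ne0$ at both ends. Chords persist under small changes of $h$, of the line, and of $u$ in $C^1_{loc}$. Let $\mathcal Z$ consist of the constants $0,1$ and the translates of $U$.

\begin{Lemma}\label{lem:chord}
Let $u\ge0$ be a bounded solution of $-\D u+u=u^p$ in $\Rn$, with $u\notin\mathcal Z$. Then, for some $e$, $u$ has two chords in the direction $e$ whose midpoints have different components along $e$.
\end{Lemma}
\begin{pf}
Suppose not. The function $u$ is positive, analytic and nonconstant. We first note:
\begin{description}
\item[$(*)$] given $t>0$, there are no arbitrarily large balls on which $u\ge t$ and $u\ne1$.
\end{description}
Indeed, on such balls $|u-1|$ would be a positive supersolution of $-\D-c$.

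If $u$ has no chord, then by Sard's theorem it is quasiconvex on every line. So its sublevel sets are convex, and $u\ge t$ on a half-space for each $t<\sup u$. If $\sup u>1$ this contradicts $(*)$. If $\sup u\le1$, then $u<1$ by the strong maximum principle, and $(*)$ is contradicted again.

Thus $u$ has chords for an open set of directions $e$. For each such $e$ the ends of the chords fill an open set. By our assumption and analyticity, $u$ is invariant under the reflection in a hyperplane orthogonal to $e$. Hence the linear parts of the isometries preserving $u$ exhaust $O(n)$. The translations preserving $u$ form an $O(n)$-invariant proper subgroup of $\Rn$, which must be trivial. So the isometry group of $u$ is isomorphic to $O(n)$. Its element with linear part $-\mathrm{Id}$ is central and has a unique fixed point. It follows that $u$ is radial about that point.

There are no radii $r_1<r_2<r_3$ with $u(r_1)<u(r_2)>u(r_3)$, since they would give two disjoint chords on a line through the centre. Hence $u(r)$ is eventually monotone, with limit $0$ or $1$. By $(*)$ the limit is $0$. Then $u$ is a translate of $U$, a contradiction.
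\end{pf}

\begin{Lemma}\label{lem:split}
Let $u_\e$ be a sequence of solutions of $(P_\e)$ which tend to $0$ uniformly outside $B_{R/\e}$. Suppose that
\begin{equation}\tag{M}
\e^{1+\kappa}\int u_\e^2\to0 .
\end{equation}
Then there are configurations with $D\to\infty$ and $\|u_\e-\sum U_i\|_\infty\to0$. Condition {\rm(M)} holds automatically if $n<\kappa+1$, or if $n=\kappa+1\ge3$.
\end{Lemma}
\begin{pf}
Write $u=u_\e$. Blowing up at a maximum point and using the Liouville theorem of \cite{GS}, we see that $u$ is uniformly bounded. By the maximum principle $u\le Ce^{-c(|x|-R/\e)}$. Hence
\begin{equation}\label{eq:A}
\int|\n V_\e|u^2\le C\e^{1+\kappa}\int u^2\le C\e^{1+\kappa-n}.
\end{equation}
Every sequence of translates of the $u_\e$ subconverges in $C^2_{loc}$ to a bounded solution of $-\D u+u=u^p$. We call these solutions the local limits.

\medskip\noindent{\sl Step 1: a flux inequality.}
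Fix $b>1+\sup_{\e,x}V_\e$ and put $f=u^p+(b-V_\e)u$. Then $u=G*f$, where $G$, the kernel of $(-\D+b)^{-1}$, is radial and strictly decreasing.

Fix a unit vector $e$. Consider the components $I=(I^-,I^+)$ of the sets $\{f>h\}\cap(x'+\R e)$, for $h>0$ and $x'\perp e$. Let $dI$ mean summation over components followed by integration in $dx'dh$. Thus $\int\phi f=\int dI\int_I\phi$. Let $m(I)$ be the component along $e$ of the midpoint of $I$, and set
$$
\Psi(I,J)=\int_I\int_J\partial_eG(x-z)\,dz\,dx=-\Psi(J,I).
$$
Let $I,J$ lie on different lines. On the line of $I$, the function $\int_JG(x-z)dz$ decreases strictly with $|x\cdot e-m(J)|$. The number $\Psi(I,J)$ is its increment along $I$. Hence $\Psi(I,J)>0$ if $m(I)<m(J)$.

Since $\n G\in L^1$, Fubini's theorem and antisymmetry give, for every $s\in\R$,
$$
\mathcal F_e(s):=\iint_{m(I)\le s<m(J)}\Psi(I,J)\,dI\,dJ=\int_{m(I)\le s}\big(u(I^+)-u(I^-)\big)\,dI .
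$$
At both ends of $I$ we have $u^p+(b-V_\e)u=h$. Therefore $|u(I^+)-u(I^-)|\le h\int_I|\n V_\e|$, and
\begin{equation}\label{eq:flux}
\mathcal F_e(s)\le\frac12\int|\n V_\e|f^2\le C\e^{1+\kappa}\int u^2 .
\end{equation}

\noindent{\sl Step 2: splitting.}
Suppose that a local limit $u_0$ is not in $\mathcal Z$. The corresponding translates of $f$ converge in $C^1_{loc}$ to $u_0^p+(b-1)u_0$, which has the same chords as $u_0$. Take the two chords of Lemma \ref{lem:chord}, and move them slightly so that they lie on different lines. The chords of $f$ close to them contribute at least $c>0$ to $\mathcal F_e(s)$, for all $s$ in an interval of length $c$. Under (M) this contradicts \eqref{eq:flux}. So all local limits lie in $\mathcal Z$.

Choose $\rho$ with $U(\rho)<1/4$. The continuous function $\underline u(x)=\min_{|z-x|\le\rho}u(z)$ then omits the value $1/2$ for small $\e$, and it vanishes at infinity. So $\underline u<1/2$, and $1$ is not a local limit. The local maxima of $u$ above the level $1/2$ now form the required configuration.

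\medskip\noindent{\sl Step 3: verification of {\rm(M)}.}
If $n<\kappa+1$, use \eqref{eq:A}. Let $n=\kappa+1\ge3$, so that $\mathcal F_e\le C$. Fix a small $\delta>0$. Call a unit lattice cube \emph{bad} if, on the concentric ball of radius $1/\delta$, the uniform distance of $u$ from $\mathcal Z$ exceeds $\delta$.

By Step 2 and compactness, there are finitely many directions $e$ such that each bad cube contributes at least $c_\delta$ to one of the integrals $\int_{|s|\le(R+1)/\e}\mathcal F_e\,ds$. It does so through chords within distance $C_\delta$ of the cube. Hence there are $O(1/\e)=o(\e^{1-n})$ bad cubes.

So all but $o(\e^{1-n})$ vertical columns of cubes contain no bad cube. In such a column $\underline u<1/2$, as before. Thus the mean of $u^2$ over the ball of radius $1/\delta$ about any of its cubes is $O(\delta^2)$. Summing over the cubes, we get $\limsup\e^n\int u^2\le C\delta^2$, and (M) follows.
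\end{pf}

\begin{Proposition}\label{pr:nec}
If a sequence of solutions of $(P_\e)$ satisfies {\rm(M)} and has the limit density $\mu$, then $\mu$ is balanced.
\end{Proposition}
\begin{pf}
By Lemma \ref{lem:split} we may apply Lemma \ref{lem:force}, with $c_i=0$ and $\tau\to0$. Let $X\in C^1$, $X_i=X(\e x_i)$ and $S=\e\sum_{i<j}r_{ij}\psi(r_{ij})$. Multiply \eqref{eq:bal} by $X_i$ and sum. By antisymmetry and \eqref{eq:est},
$$
w\sum_iX_i\cdot\n W(\e x_i)=-\sum_{i<j}\psi(r_{ij})\frac{x_j-x_i}{r_{ij}}\cdot(X_j-X_i)+o(S+wk).
$$
The choice $X(y)=y$ shows that $S=O(wk)$. If $X$ is monotone, every term of the last sum is nonnegative. Divide by $wk$ and use Remark \ref{rem:emp}.
\end{pf}

\section{Nets}\label{sec:nets}

\subsection{Definitions}

A \emph{net} is a finite connected graph with straight edges, whose vertices $y_a$ affinely span $\Rn$. It carries coefficients $q_{ab}>0$ on the edges and masses $m_a\ge0$, not all zero, such that
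\begin{equation}\label{eq:net}
\Phi_a(y,q):=\sum_{b\sim a}q_{ab}(y_b-y_a)-m_a\n W(y_a)=0\qquad\text{for all }a .
\end{equation}
The vector $q_{ab}(y_b-y_a)$ is the \emph{force} of the edge $ab$ on $a$. A vertex is \emph{loaded} if $m_a>0$, and we then require $\n W(y_a)\ne0$.

For $X\in\h$ we have the identity
\begin{equation}\label{eq:noe}
\sum_a\Phi_a(y,q)\cdot X(y_a)\equiv0 .
\end{equation}
So the range of $D\Phi$ at a net is orthogonal to the vectors $(X(y_a))$, $X\in\h$. The net is \emph{regular} if there is no other vector orthogonal to this range. Explicitly, every $(v_a)$ such that
\begin{equation}\label{eq:reg}
(v_b-v_a)\cdot(y_b-y_a)=0\ \ (a\sim b),\qquad\sum_{b\sim a}q_{ab}(v_b-v_a)=m_aD^2W(y_a)v_a
\end{equation}
must be the restriction of an element of $\h$.

A net is \emph{embedded} if its vertices are distinct and its edges meet only at common ends. Fix $\theta=\kappa/(100(1+\kappa))$. An embedded net is \emph{good} if
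\begin{description}
\item[$(G1)$] any two edges at a vertex make an angle larger than $\pi/3$;
\item[$(G2)$] each loaded vertex $y_a$ has exactly two edges; they lead to unloaded vertices, and they make angles less than $\theta$ with $\ts$ and $-\ts$ respectively, for some unit vector $\ts\perp\n W(y_a)$.
\end{description}

A \emph{star} consists of $r\ge3$ nonzero forces $F_1,\dots,F_r$ with distinct directions, a mass $m\ge0$ and a vector $g$, with $\sum F_j=mg$. In an embedded net, each vertex with at least three edges defines a star, with $g=\n W(y_a)$.

A \emph{junction} for a star is a finite connected graph with straight edges, positive coefficients, and nonnegative masses of sum $m$, together with some rays issuing from its vertices. We require the following.
\begin{itemize}
\item Each ray has the direction of some $F_j$ and pulls its base with a positive multiple of $F_j$. The forces of the rays in this direction add up to $F_j$.
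\item At each vertex, the forces of edges and rays add up to its mass times $g$.
\item The whole figure, rays included, is embedded.
\end{itemize}
Good junctions are defined by $(G1)$ and $(G2)$, with $g$ in place of $\n W$. Rays count as edges in $(G1)$ and are not allowed at loaded vertices. A star is \emph{resolvable} if, for all large $N$, it has a good junction in which each $F_j$ is split into $\lfloor N|F_j|\rfloor$ equal parts.

\subsection{Removing the small angles}

\begin{Lemma}\label{lem:ins}
{\rm(a)} Suppose that every vertex of an embedded regular net defines a resolvable star. Then any neighbourhood of the net contains good regular nets whose mass distributions are arbitrarily close, in the weak sense, to $\sum m_a\delta_{y_a}$.

{\rm(b)} Suppose that a star has a junction with a single ray for each force, and that every vertex of this junction defines a resolvable star. Then the star is resolvable.
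\end{Lemma}
\begin{pf}
(a) Fix a large $N$. For each $a$ take a corresponding good junction, with vertices $\eta_\alpha$, $\alpha\in J_a$. Place one of them, $\alpha_a$, at the origin.

An edge $ab$ gives the same number $l$ of rays at both ends. Project their bases on the hyperplane orthogonal to the edge. We get distinct points $s_1,\dots,s_l$ at $a$, and distinct points $s_1',\dots,s_l'$ at $b$. Number them so that $\sum s_i\cdot s_i'$ is maximal. Then
\begin{equation}\label{eq:match}
(s_i-s_j)\cdot(s_i'-s_j')\ge0 .
\end{equation}
Replace the $i$-th pair of rays by an edge between their bases, with coefficient $q_{ab}/l$. Put the vertex $\alpha\in J_a$ at $y_a+h\eta_\alpha$, and divide the coefficients of the junctions by $h$.

Consider the equations \eqref{eq:net} of the new graph, and add a term $\beta(y_a)$, $\beta\in\h$, to the equation at $\alpha_a$. The unknowns are $y,q,\beta$ and the $\eta_\alpha$ with $\alpha\ne\alpha_a$. The system is $C^1$ up to $h=0$, where the given data and $\beta=0$ solve it.

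At $h=0$ the sum of the equations over $J_a$ is $\Phi_a(y,q)+\beta(y_a)$. These sums do not involve $\eta$, and by regularity they form a submersion. The equations at $\alpha\ne\alpha_a$ are affine in $\eta$, with invertible linear part, because junctions are connected. So the whole system is a submersion, and it has nearby solutions for small $h>0$.

By \eqref{eq:noe} these solutions satisfy $\sum|\beta(y_a)|^2=0$, that is, $\beta=0$. We thus have a net. The system is still a submersion, so the new $D\Phi$ has corank at most $\dim\h$, and the net is regular.

By \eqref{eq:match}, two edges coming from the same $ab$ stay at distance at least $ch$ from each other. Magnified by $1/h$ around $y_a$, the net converges to the chosen junction, and edges coming from different edges at $a$ leave in different directions. Hence the net is embedded for small $h$. Conditions $(G1)$ and $(G2)$ are open, so it is good.

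(b) Argue in the same way, keeping $q$ and the forces of the outer rays fixed, and letting $\beta$ be a constant vector. The summed equations form a submersion in $(y,\beta)$ because the graph is connected. Adding all the equations gives $\beta=0$.
\end{pf}

The next proof combines Maxwell's reciprocal figures with the mesh generation method of Chew \cite{Ch}.

\begin{Lemma}\label{lem:free}
Every star with $m=0$ is resolvable.
\end{Lemma}
\begin{pf}
Let first $r=3$. In the plane of the forces there is a triangle $\mathcal T$ with outer normals $F_j/|F_j|$ and sides of length $N|F_j|$. Divide the $j$-th side into $\lfloor N|F_j|\rfloor$ equal segments. Their length lies in $[1,1+O(1/N)]$. To the division points add, as long as possible, points of $\mathcal T$ at distance at least $1$ from all the previous ones. The new points are interior, and every point of $\mathcal T$ is at distance less than $1$ from the final set $E$.

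We claim that, for large $N$, a triangle with vertices in $E$ whose open circumdisc misses $E$ has all angles less than $2\pi/3$.

Suppose first that its sides are at least $1$ and that some angle is at least $2\pi/3$. Then its diameter is at least $\sqrt3$ and its circumradius is at least $1$. So the circumcentre lies outside $\mathcal T$. A segment from an interior point of the triangle to the circumcentre leaves $\mathcal T$ through some side. The line of that side cuts the disc along a subset of one division segment, and the triangle lies in the smaller cap. So its diameter is at most $1+O(1/N)$, a contradiction.

Suppose next that it has a side shorter than $1$. The ends of this side are division points on two sides of $\mathcal T$ which meet at an angle $\alpha<\pi/3$. If their distances from the corner are $s$ and $t$, then $(s-t)^2+4st\sin^2(\alpha/2)<1$. Hence $s,t$ are bounded and both are within $O(1/N)$ of the same integer. So the short side makes the angles $\frac\pi2\pm\frac\alpha2+o(1)<\frac{2\pi}3$ with the two sides of $\mathcal T$. This bounds two angles of our triangle. Each point of $E$ is in at most one short pair, so the short side is the shortest one and the third angle is acute. The claim is proved.

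Give the points $z\in E$ heights which are a small generic perturbation of $|z|^2$. Their convex envelope is piecewise affine on a Delaunay triangulation of $E$. To each triangle associate the gradient of the envelope on it, and join the points associated with adjacent triangles. By convexity each such edge points along the outer normal of the common side. For each boundary segment draw a ray in the outer normal direction. This figure is the singular set of the Legendre transform of the envelope, so it is embedded.

Let each edge or ray pull with a force of size $1/N$ times the length of the corresponding side. Each vertex is in equilibrium, because the outer normals of a triangle, weighted by the side lengths, add up to zero. The angles are supplementary to those of the triangles, so $(G1)$ holds. This settles the case $r=3$.

Let now $r\ge4$, and let $F_1,F_2$ make the smallest angle. The open plane sector between them contains no other $F_j$. Join $0$ to the point $F_1+F_2$ by an edge with coefficient $1$. Attach the rays $F_1,F_2$ to the latter point and the other rays to $0$. This is a junction whose stars have $3$ and $r-1$ forces. We conclude by induction and Lemma \ref{lem:ins}(b).
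\end{pf}

\begin{Lemma}\label{lem:load}
Consider a star with $mg\ne0$. Suppose that it has two forces $A,B$ with $|A|=|B|$, such that $-A$ and $B$ make angles less than $\theta$ with a unit vector $\ts\perp g$. Suppose that $E=mg-A-B$ makes an angle less than $\theta$ with $g$, and that no force has the direction of $-E$. Then the star is resolvable.
\end{Lemma}
\begin{pf}
Let first the forces be $A,B,E$. Put $k=\lfloor N|A|\rfloor$, $l=\lfloor N|E|\rfloor$, $P_0=-A$ and, for $1\le i\le2l-1$,
$$
P_i=P_{i-1}-\frac El\quad(i\text{ odd}),\qquad P_i=P_{i-1}+\frac{mg}{l-1}\quad(i\text{ even}).
$$
Then $P_{2l-1}=B$. All the $P_i$ are within $O(1/l)$ of the segment $[-A,B]$, so they make angles less than $\theta$ with $\ts$.

Let $\eta_1=0$ and $\eta_{i+1}=\eta_i+P_i$. Take the vertices $\eta_{ij}=\eta_i+jE$, for $1\le i\le2l-1$ and $1\le j\le k$.
\begin{itemize}
\item Join $\eta_{ij}$ to $\eta_{i+1,j}$ with the force $P_i/k$. Attach rays with forces $A/k$ and $B/k$ to $\eta_{1j}$ and $\eta_{2l-1,j}$ respectively.
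\item For even $i$, give $\eta_{ij}$ the mass $m/(k(l-1))$.
\item For odd $i$ and $j<k$, join $\eta_{ij}$ to $\eta_{i,j+1}$ with the force $jE/(kl)$. Attach a ray with force $E/l$ to $\eta_{ik}$.
\end{itemize}
Every vertex is in equilibrium, and $(G1)$, $(G2)$ hold. Some linear form vanishes on $E$ and is positive on all the $P_i$, so the figure is embedded.

In general, put the mass and the rays $A,B$ at $0$. Join $0$ to the point $E$ with coefficient $1$, and attach the other rays there. None of them passes through $0$. Wherever one of them crosses the ray $A$ or $B$, add a vertex. All the stars of this junction are resolvable, by the first case and Lemma \ref{lem:free}. Now apply Lemma \ref{lem:ins}(b).
\end{pf}

\subsection{Approximation of balanced measures}

A \emph{hill} is a compact connected component $K$ of a set $\{W\ge t\}$ such that $\n W\ne0$ on $K\cap\{W=t\}$. We shall assume
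\begin{description}
\item[$(A3)$] the critical set of $W$ has empty interior, $K$ is a hill, and every Killing field $X$ with $X\cdot\n W=0$ on $K$ belongs to $\h$.
\end{description}
We use the following consequence of the Debrunner--Flor theorem \cite{DF}: a monotone map from a subset of $\Rn$ into a closed ball extends to a monotone map from $\Rn$ into the same ball. The duality between cables and monotone fields in Step 2 below is the one of \cite{BMMS}.

\begin{Proposition}\label{pr:app}
Let $(A3)$ hold and let $\mu$ be balanced, with support in the interior of $\conv K$. Then $\mu$ is a weak limit of mass distributions of good regular nets contained in a fixed ball.
\end{Proposition}
\begin{pf}
{\sl Step 1: a frame.}
For a Killing field $X$ we have $\int_KX\cdot\n W=\int_K\operatorname{div}((W-t)X)=0$. So if $X\notin\h$, the function $X\cdot\n W$ is nonconstant on $K$ and negative somewhere in $K$. The unit sphere of the Killing fields modulo $\h$ is compact. Hence there is a finite set $Y_0$ of noncritical interior points of $K$ such that, for Killing fields,
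\begin{equation}\label{eq:Y0}
X\cdot\n W\ge0\text{ on }Y_0\quad\text{or}\quad\n(X\cdot\n W)=0\text{ on }Y_0\qquad\Longrightarrow\qquad X\in\h .
\end{equation}

Let $Y=\{y_1,\dots,y_r\}$ minimize $\sum_{i<j}|y_i-y_j|^{-2n}$ on $K^r$. By the Lagrange multiplier rule, the complete graph on $Y$ satisfies \eqref{eq:net} with all coefficients positive and with nonnegative masses carried by $Y\cap\partial K$.

The minimal distance $d$ in $Y$ is $O(r^{-1/n})$. If $z\in K$ has distance $\rho$ from $Y$, moving to $z$ one point of a closest pair shows that $d^{-2n}\le r\rho^{-2n}$. Hence $\rho=O(r^{-1/2n})$, and $Y$ becomes dense in $K$ as $r\to\infty$. Since $K$ satisfies a uniform interior ball condition, we can fix $r$ so large that the interior of $\conv Y$ contains:
\begin{itemize}
\item the set $Y_0$ and a compact neighbourhood $\mathcal O$ of the support of $\mu$;
\item for every $y\in\partial K$ and every unit vector $\ts\perp\n W(y)$, a point $z$ such that $z-y$ makes an angle less than $\theta$ with $\ts$.
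\end{itemize}

Put $S_0=Y_0\cup(Y\cap\partial K)$ and $S=Y\cup Y_0\cup Y_1$, where $Y_1\subset\mathcal O$ is any finite set. Let $\mathcal P$ be the polyhedron of monotone maps $X:S\to\Rn$ such that $X\cdot\n W\ge-1$ on $S_0$. We claim that
\begin{equation}\label{eq:P}
\min_{X_0\in\h}\ \max_S|X-X_0|\le C\qquad\text{for }X\in\mathcal P,
\end{equation}
with $C$ independent of $Y_1$.

For monotone $X$, $z\in Y_0\cup Y_1$ and $y\in Y$, we have $X(z)\cdot(y-z)\le X(y)\cdot(y-z)$. A ball of fixed radius about $z$ lies in $\conv Y$, so
\begin{equation}\label{eq:int}
|X(z)|\le C\max_Y|X| .
\end{equation}
Subtracting a Killing field preserves monotonicity. It therefore suffices to prove \eqref{eq:P} for $Y_1=\emptyset$. By compactness, we need only show that a monotone $X$ with $X\cdot\n W\ge0$ on $S_0$ lies in $\h$.

Pair the equilibrium equations of $Y$ with $X$. We get a vanishing sum of nonnegative terms, so $(X(y_i)-X(y_j))\cdot(y_i-y_j)=0$ for all $i,j$. Thus $X$ agrees with a Killing field on $Y$. By \eqref{eq:int} it does so on $S$, and \eqref{eq:Y0} gives $X\in\h$. This proves \eqref{eq:P}.

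\medskip\noindent{\sl Step 2: discretization.}
For small $h>0$, split the support of $\mu$ into finitely many Borel sets $E_j$ of diameter at most $h^2$, and choose $y_j'\in E_j$. Let $z_j$ be a noncritical point within $h^2$ of $y_j'-h\n W(y_j')$. Put $Y_1=\{z_j\}$ and
$$
\mathcal L(X)=\sum_j\mu(E_j)\,X(z_j)\cdot\n W(z_j).
$$
We show that $\mathcal L\le Ch$ on $\mathcal P$. Since $\mathcal L$ vanishes on $\h$, by \eqref{eq:P} we may assume that $X$ is monotone on all of $\Rn$ and bounded by $C$. Let $X_h$ be its mollification at scale $h^2$, which is smooth and monotone.

If $y$ is within $h^2$ of $E_j$, then $y-z_j=h\n W(y_j')+O(h^2)$. By monotonicity, $(X(y)-X(z_j))\cdot\n W(y_j')\ge-Ch$. Hence $X(z_j)\cdot\n W(z_j)\le X_h\cdot\n W+Ch$ on $E_j$. Since $\mu$ is balanced, $\mathcal L(X)\le Ch$.

By linear programming duality there are $m_s'\ge0$ and $q_{yz}\ge0$, with $\sum m_s'\le Ch$, such that for all $X:S\to\Rn$
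$$
\mathcal L(X)+\sum_{s\in S_0}m_s'\,X(s)\cdot\n W(s)+\sum_{\{y,z\}\subset S}q_{yz}(X(y)-X(z))\cdot(y-z)=0 .
$$
This is \eqref{eq:net} for the complete graph on $S$. The sum of the last two terms, taken with all coefficients equal to $1$, is also bounded on $\mathcal P$. The same duality therefore gives an identity of this form without $\mathcal L$ and with all coefficients at least $1$. Adding a small multiple of it, we may assume that all the $m_s'$ and $q_{yz}$ are positive. We now have a net on $S$ whose mass distribution tends to $\mu$ as $h\to0$.

\medskip\noindent{\sl Step 3: two horizontal edges at each load.}
For each loaded $y\in S$ take a unit vector $\ts\perp\n W(y)$. Take points $z_\pm$ in the interior of $\conv Y$ such that $z_\pm-y$ makes an angle less than $\theta$ with $\pm\ts$. Choose these points in general position. Then the line $yz_\pm$ contains no third point of $S$ and no other new point, and the sum of the unit vectors along $z_+-y$ and $z_--y$ is not a multiple of $\n W(y)$.

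For $z=z_\pm$, write $\sum_{s\in S}\lambda_s(s-z)=0$ with all $\lambda_s>0$ and $\lambda_y|y-z|=1$. Join $z$ to every $s\in S$ with the coefficient $\tau\lambda_s$, and decrease each $q_{ss'}$ by $\tau\lambda_s\lambda_{s'}/\sum_S\lambda$. This preserves \eqref{eq:net}. For small $\tau>0$ all coefficients stay positive.

The forces $A,B$ of the edges $yz_-,yz_+$ both have size $\tau$. The direction of $m_y\n W(y)-A-B$ varies injectively with $\tau$, while the directions of the edges are fixed. So for all small $\tau$ the angle conditions of Lemma \ref{lem:load} hold at every loaded vertex.

\medskip\noindent{\sl Step 4: embedding and regularity.}
Add as vertices the crossing points of nonparallel edges. Cut every edge at the vertices which it contains, and merge coincident pieces by adding their forces. The resulting net is embedded. All its stars are resolvable, by Lemmas \ref{lem:free} and \ref{lem:load}.

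Let $v$ satisfy \eqref{eq:reg} on this net. Along each old edge, the component of $v$ in the direction of the edge is constant. Hence $v$ agrees on the old vertices with a Killing field $X=\Omega y+X(0)$. By \eqref{eq:net},
$$
\sum_{b\sim a}q_{ab}(X(y_b)-X(y_a))=m_a\Omega\n W(y_a).
$$
So $v-X$ is harmonic for the weights $q$ at the new vertices, which are unloaded. Therefore $v=X$ everywhere. At the points of $Y_0$, \eqref{eq:reg} now reads $\Omega\n W=D^2W\,X$, that is, $\n(X\cdot\n W)=0$. By \eqref{eq:Y0}, $X\in\h$. Thus the net is regular, and Lemma \ref{lem:ins}(a) applies.
\end{pf}

\section{From nets to solutions}\label{sec:real}

\begin{Proposition}\label{pr:real}
Given a good regular net, $(P_\e)$ has for all small $\e$ a solution $u_\e$ with $\|u_\e-\sum U_i\|_\infty\to0$, such that the sets $\{\e x_i\}$ converge to the union of the edges in the Hausdorff distance. These solutions satisfy {\rm(M)} and have the limit density $\sum m_a\delta_{y_a}/\sum m_a$.
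\end{Proposition}
\begin{pf}
Denote the given vertices by $y_a^0$. Orient each edge $e$ from $e^-$ to $e^+$, so that one edge enters and one leaves each loaded vertex. Write $y_e=y_{e^+}-y_{e^-}$ and $P_e^0=q_ey_e^0$. Let $\delta>0$ be small. The exponents $\gamma$ below do not depend on $\delta$, and we take $\delta<\frac1{10}\min\{\gamma,\kappa,1\}$. Set
\begin{gather*}
\ell=\log\frac1\e,\qquad M=\lfloor\e^{-2\delta}\rfloor,\qquad J_a=\lfloor m_a\e^{\delta-1}\rfloor,\qquad Q=\Big\lceil\frac{10(1+\kappa)}\kappa\Big\rceil,\\
T=wM\e^{\delta-1}\sim c\,\e^{\kappa-\delta},\qquad N_e=\Big\lfloor\frac{|y_e^0|}{\e L(T|P_e^0|)}\Big\rfloor .
\end{gather*}

\noindent{\sl Step 1: a model system.}
For $z=(y,P,\beta)$, with $\beta\in\h$, define $\Theta(z)$ by
$$
\Theta_a=\sum_{e^-=a}P_e-\sum_{e^+=a}P_e-m_a\n W(y_a)-\beta(y_a),\qquad
\Theta_e=y_e-\e N_e\,\xi(TP_e).
$$
At $z^0=(y^0,P^0,0)$ we have $\Theta=O(\e\ell)$. By \eqref{eq:xi}, $D^2\Theta$ is bounded near $z^0$. We claim that $D\Theta(z^0)$ has a right inverse $\Gamma$ of norm $O(\ell^3)$.

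Let $\Pi_e$ be the orthogonal projection on the direction of $e$. Up to an error $O(\e\ell)$, which does not affect the claim, the derivative of $\e N_e\xi(TP_e)$ is
$$
q_e^{-1}\big(\mathrm{Id}-\Pi_e-\lambda_e^{-1}\Pi_e\big),\qquad c\ell\le\lambda_e\le C\ell .
$$
Its inverse is $q_e(\mathrm{Id}-(1+\lambda_e)\Pi_e)$. After eliminating the variation of $P$, we are left with the map $(v,\beta)\mapsto(\mathcal B-\mathcal A)v-(\beta(y_a^0))$. Here $\mathcal A,\mathcal B$ are the symmetric matrices of the forms
$$
\sum q_e|v_e|^2+\sum m_aD^2W(y_a^0)[v_a,v_a]\qquad\text{and}\qquad\sum q_e(1+\lambda_e)|\Pi_ev_e|^2 .
$$
Regularity says that $\ker\mathcal A\cap\ker\mathcal B=\h$. It suffices to show that $(\mathcal A-\mathcal B)^{-1}=O(\ell)$ on $\h^\perp$.

Split $\h^\perp$ into $H_0=\h^\perp\cap\ker\mathcal B$ and its orthogonal complement $H_1$, on which $c\ell\le\mathcal B\le C\ell$. These spaces do not depend on $\e$. The Schur complement on $H_0$ is
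$$
\mathcal A_{00}+\mathcal A_{01}(\mathcal B-\mathcal A_{11})^{-1}\mathcal A_{10}.
$$
The second term is $O(1/\ell)$. On $\ker\mathcal A_{00}$ it is at least $c/\ell$, since $\mathcal A_{10}$ is injective there. Eliminating the range of $\mathcal A_{00}$ changes it only by $O(\ell^{-2})$. The claim follows. In particular
\begin{equation}\label{eq:Th}
\Theta(z^0+\Gamma\zeta)=\zeta+O(\e^{3\delta/4})\qquad\text{for }|\zeta|\le\e^{\delta/2}.
\end{equation}

\noindent{\sl Step 2: the configurations.}
Put one spike at each vertex and replace each edge $e$ by a \emph{chain}, that is, a path of $N_e$ bonds. If $e$ leaves the loaded vertex $a$, attach a \emph{fringe}, that is, a pendant path of $M$ bonds, to each of the spikes number $Q,2Q,\dots,J_aQ$ of the chain. Note that $J_aQ/N_e=O(\e^\delta\ell)$. Chain bonds are oriented like $e$, and fringe bonds away from the chain.

Our unknowns are $\zeta$ and one vector $r_j$ for each bond $j$. They range over the compact convex set
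\begin{equation}\label{eq:box}
|\zeta|\le\e^{\delta/2},\qquad|r_j|\le T\e^{3\delta/4}\ \text{ on chains},\qquad|r_j|\le w\e^{3\delta}\ \text{ on fringes}.
\end{equation}
Let $(y,P,\beta)=z^0+\Gamma\zeta$, and place the spike $a$ at $y_a/\e$. For a bond $j$ of the chain $e$ with $i$ fringes beyond it, put
$$
P_j^*=TP_e-iwM\n W(y_{e^-}).
$$
Give this bond the vector $\xi(P_j^*+r_j)+d_e/(\e N_e)$, where
\begin{equation}\label{eq:de}
d_e=y_e-\e\sum_{j\in e}\xi(P_j^*+r_j)=\Theta_e+O(\e^{3\delta/4}).
\end{equation}
Then the chain closes up exactly. By \eqref{eq:Th} the correction $d_e/(\e N_e)$ is $o(1)$.

For a bond $j$ of the fringe attached at the point $x_*$, with $i$ spikes beyond it, put
$$
P_j^*=-iw\n W(\e x_*),
$$
and give this bond the vector $\xi(P_j^*+r_j)$. We have defined a configuration which depends continuously on the unknowns.

\medskip\noindent{\sl Step 3: separation.}
Chain bonds have length $(\kappa-\delta+o(1))\ell$. Fringe bonds have length between $(1+\kappa-2\delta+o(1))\ell$ and $(1+\kappa+o(1))\ell$. We claim that, if $\delta$ is small, two spikes which are not joined by a bond satisfy:
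\begin{description}
\item[$(a)$] if both are on chains, their distance is at least $(\kappa+\gamma)\ell$, and at least $c\ell$ times their distance in the graph;
\item[$(b)$] otherwise their distance is at least $(1+\kappa+\gamma)\ell$.
\end{description}
A chain bond with no fringe beyond it is parallel to its edge up to $o(1)$. For the other chain bonds, $P_j^*/T$ is within $o(1)$ of the segment joining the vectors $P^0$ of the two edges at the loaded vertex. By $(G2)$, all bonds of those two chains make angles less than $\theta$ with $\ts$. So $(a)$ follows from $(G1)$ and embeddedness.

Since $M\ell\e^{3\delta}\to0$, a fringe stays within $o(1)$ of the half-line from $x_*$ in the direction $-\n W(\e x_*)$. This direction is orthogonal to $\ts$ up to $o(1)$. Consider a spike of the fringe at distance $s$ from $x_*$, and a spike of the two adjacent chains at distance $d$ from $x_*$. Their squared distance is at least $s^2+d^2-4\theta sd$. For the first spike of the fringe and $d\neq0$, this is at least $s^2+d^2/2$, by the choice of $\theta$. For the later spikes it is at least $(1-4\theta^2)s^2$, and $s$ is at least the length of two bonds, up to $o(1)$.

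If two fringes at the same vertex are attached at distance $d$, then $d\ge6(1+\kappa)\ell$ and their directions differ by $O(\e d)$. So they stay at distance at least $d/2$. Spikes of one fringe which are not neighbours are at least two bonds apart, up to $o(1)$. All remaining pairs are at distance at least $c/\e$. This proves $(b)$.

\medskip\noindent{\sl Step 4: the reduced equations.}
Apply Lemmas \ref{lem:LS} and \ref{lem:force}, where now $\tau\le\e^\gamma$. For a fringe bond $j$ from $i$ to $i'$, put $\widehat F_j=F_{ii'}$. For a chain bond $j$, let $\widehat F_j$ be the sum of the $F_{ii'}$ over all spikes $i$ before $j$ and $i'$ after $j$ on that chain, ends included. Move all the other pair forces into the terms $g_i$. By antisymmetry, \eqref{eq:bal} becomes
\begin{equation}\label{eq:red}
\mathcal R_i=\sum_{j\text{ leaving }i}\widehat F_j-\sum_{j\text{ entering }i}\widehat F_j-\widehat g_i .
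\end{equation}
Let $E_j$ be $\widehat F_j$ minus the value of $F$ at the vector of the bond $j$. From \eqref{eq:est}, $(a)$ and $(b)$ we get
\begin{align*}
&E_j=O(T\e^\gamma),&&\textstyle\sum_i|\widehat g_i|=O(w/\e+T\e^\gamma)=O(T\e^\delta)&&\text{on the chains},\\
&E_j=O(wM\e^\gamma),&&\widehat g_i=w\big(\n W(\e x_i)+O(\e^\gamma)\big)&&\text{on the fringes}.
\end{align*}

We now write down the bond forces which would put every spike other than the vertices in equilibrium. On a fringe, let $\widetilde P_j=-\sum\widehat g_i$, summed over the spikes beyond $j$. On the chain $e$, let $\widetilde P_j=TP_e-\sum\widehat g_i$, summed over the interior spikes of the chain beyond $j$ and over their fringes.

A spike of a fringe at $a$ satisfies $\e x_i=\e x_*+O(\e M\ell)=y_a+O(\e^\delta\ell)$. Hence $r_j':=\widetilde P_j-E_j-P_j^*$ is $O(T\e^\delta\ell)$ on chains and $o(w\e^{3\delta})$ on fringes. Moreover, since $wMJ_a=T(m_a+O(\e^{1-\delta}))$,
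\begin{equation}\label{eq:da}
d_a:=\frac1T\Big(\sum_{j\text{ leaving }a}\widetilde P_j-\sum_{j\text{ entering }a}\widetilde P_j-\widehat g_a\Big)-\beta(y_a)=\Theta_a+O(\e^\delta\ell).
\end{equation}
By \eqref{eq:Th}, \eqref{eq:de} and \eqref{eq:da}, the continuous map
$$
(\zeta,r)\longmapsto\big(\zeta-(d_a,d_e),\ r'\big)
$$
sends the set \eqref{eq:box} into itself. By Brouwer's theorem it has a fixed point. There $d_e=0$, so every bond has the vector $\xi(P_j^*+r_j)$, and $r=r'$ gives $\widehat F_j=\widetilde P_j$. By \eqref{eq:red} and $d_a=0$, we have $\mathcal R_a=T\beta(y_a)$ at the vertices and $\mathcal R_i=0$ at all other spikes.

\medskip\noindent{\sl Step 5: conclusion.}
It follows that $c_i=0$ except at the vertices, where $|c_a|\le CT|\beta|$. The field $\beta(\e x)$ is Killing and orthogonal to $\n V_\e$. Multiplying \eqref{eq:proj} by $\beta(\e x)\cdot\n u$ and integrating, we obtain
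$$
0=\sum_a\int(c_a\cdot Z_a)\,\beta(\e x)\cdot\n u=T\sum_a|\beta(y_a)|^2+O(\e T|\beta|^2).
$$
The $y_a$ affinely span $\Rn$, so $\beta=0$. Thus all the $c_i$ vanish. By the maximum principle $u>0$, and $u$ solves $(P_\e)$.

The chains contain $O(1/\e)$ spikes. The fringes at $a$ contain $(m_a+o(1))\e^{-1-\delta}$ spikes, and after scaling by $\e$ they shrink to $y_a^0$. Since $\delta<\kappa$, (M) holds. Remark \ref{rem:emp} gives the limit density.
\end{pf}

\section{Main results}\label{sec:main}

We first state what we have proved for the rescaled problem.

\begin{Theorem}\label{th:gen}
Let $(A1)$--$(A3)$ hold, and let $\mu$ be a probability measure supported in the interior of $\conv K$. The following are equivalent:
\begin{description}
\item[$(1)$] $\mu$ is balanced;
\item[$(2)$] $\mu$ is the limit density of a sequence of solutions of $(P_\e)$ which satisfies {\rm(M)};
\item[$(3)$] $\mu$ is the limit density of a family of solutions, defined for all small $\e$, which satisfies {\rm(M)}.
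\end{description}
Condition {\rm(M)} can be omitted if $n<\kappa+1$, or if $n=\kappa+1\ge3$.
\end{Theorem}
\begin{pf}
Clearly $(3)$ implies $(2)$, and $(2)$ implies $(1)$ by Proposition \ref{pr:nec}. Assume $(1)$, and let $\mathcal N_j$ be nets as in Proposition \ref{pr:app}. Let $u_\e$ be the solution which Proposition \ref{pr:real} associates with $\mathcal N_{j(\e)}$. If $j(\e)\to\infty$ slowly enough, this family satisfies $(3)$. The last statement is part of Lemma \ref{lem:split}.
\end{pf}

\begin{Theorem}\label{th:HF}
Let $(V1)$ hold. Suppose that $V(y)\to V_\infty$ as $|y|\to\infty$, that $V>V_\infty$ everywhere, and that the critical set of $V$ has empty interior.

If $n=2$ or $3$, a measure is the limit density of a sequence of solutions of {\rm(HF)}, with $\lambda\to\infty$, if and only if it is balanced for $V$. In that case it is the limit density of a family of solutions defined for all large $\lambda$.

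If $n\ge4$, the same holds within the class of solutions such that $\int v^2=o\big(\lambda^{\frac2{p-1}+\frac{3-n}2}\big)$.
\end{Theorem}
\begin{pf}
Put $\e=\lambda^{-1/2}$ and $u(x)=\e^{2/(p-1)}v(\e x)$. We obtain $(P_\e)$ with $\kappa=2$ and $W_\e=W=V$, and the bound on $\int v^2$ becomes (M). By exponential decay, $v$ tends to $0$ outside some ball if and only if $u(\cdot/\e)$ does.

Given a compactly supported $\mu$, choose an open ball $B$ containing its support. The Killing fields form a finite dimensional space. So, if $B$ is large, every Killing field with $X\cdot\n V=0$ on $B$ lies in $\h$. By Sard's theorem there is a regular value $t\in(V_\infty,\inf_BV)$. The component of $\{V\ge t\}$ containing $B$ is a hill satisfying $(A3)$. Now apply Theorem \ref{th:gen}.
\end{pf}

We turn to (NLS). A rescaling allows us to assume that $V(0)=0$.

\begin{Theorem}\label{th:NLS}
Let $n\ge2$ and let $(V1)$, $(V2)$ hold. Suppose that $V(0)=0$, $\n V(0)=0$ and that $H=-D^2V(0)$ is positive definite. Assume either that the eigenvalues of $H$ are simple or that $V$ is radial. Let $\frac{n-1}{n+1}<\sigma<1$.

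A compactly supported probability measure $\mu$ is the limit density of $v_\hbar(\hbar^\sigma\,\cdot)$, for a sequence of solutions $v_\hbar$ of {\rm(NLS)} with $\hbar\to0$, if and only if
\begin{equation}\label{eq:H}
\int X(y)\cdot Hy\,d\mu\ge0\qquad\text{for every monotone }X\in C^1(\Rn,\Rn).
\end{equation}
When \eqref{eq:H} holds, such solutions exist for all small $\hbar$, and this is true for every $\sigma\in(0,1)$. If $V$ is radial, \eqref{eq:H} is equivalent to $\int y\,d\mu=0$.
\end{Theorem}
\begin{pf}
Put $u(x)=v(\hbar x)$ and $\e=\hbar^{1-\sigma}$. We obtain $(P_\e)$ with
$$
\kappa=\frac{2\sigma}{1-\sigma},\qquad W_\e(y)=\hbar^{-2\sigma}V(\hbar^\sigma y),\qquad W(y)=-\frac12Hy\cdot y .
$$
The inequality $n<\kappa+1$ is equivalent to $\sigma>\frac{n-1}{n+1}$. The hills of $W$ are ellipsoids, which exhaust $\Rn$. A Killing field with $X\cdot\n W=0$ on a hill is linear and commutes with $H$. So it vanishes if the eigenvalues are simple, and it lies in $\h$ if $V$ is radial. Thus $(A3)$ holds and Theorem \ref{th:gen} applies.

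Constant fields in \eqref{eq:H} give $\int y\,d\mu=0$. Conversely, if the barycentre is $0$ and $X$ is monotone, then
$$
\int X(y)\cdot y\,d\mu=\frac12\iint(X(y)-X(z))\cdot(y-z)\,d\mu(y)\,d\mu(z)\ge0 .
$$
This is \eqref{eq:H} when $H$ is a multiple of the identity.
\end{pf}

\begin{Remark}
Under the hypotheses of Theorem \ref{th:HF}, the following measures are balanced, and hence are limit densities.
\begin{itemize}
\item Any compactly supported probability measure on the critical set of $V$, for instance on a critical manifold as in \cite{AMS}. No nondegeneracy or topological stability is needed.
\item The uniform measure on a hill $K$, since $\int_KX\cdot\n V=-\int_K(V-t)\operatorname{div}X\le0$.
\item A suitable combination of Dirac masses at the ends $y,z$ of a diameter of a hill, since $\n V(y)$ and $-\n V(z)$ are positive multiples of $z-y$. So positive solutions can put almost all their mass at two points which are not critical.
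\end{itemize}
In Theorem \ref{th:NLS}, condition \eqref{eq:H} holds for every measure which is invariant under the reflections in the principal hyperplanes of $H$. To see this, pair each point with its reflections. In both settings, therefore, the number of positive solutions tends to infinity.
\end{Remark}

\begin{Remark}
If $X$ is Killing, both $X$ and $-X$ are monotone. So (B) contains the classical force and torque identities $\int X\cdot\n V\,d\mu=0$. It is strictly stronger than these. For radial $V$, the uniform measure on the sphere $|y|=\rho$ satisfies the identities for every $\rho>0$. By the divergence theorem it is balanced if and only if $V'(\rho)\le0$.
\end{Remark}

\end{document}
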